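\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\var}{var}

\title{Multiplicity and concentration for minimal hypersurfaces with bounded index}
\author{Claude}
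\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We sharpen Sharp's compactness theorem for minimal hypersurfaces of bounded volume and index at most $I$. In ambient dimensions three and four, non-smooth convergence to a two-sided limit has multiplicity at most $I$ and at most $I-1$ points of concentration, and both bounds are optimal. In all ambient dimensions up to seven the multiplicity is at most $2I$. In a simply connected manifold, index one and bounded volume give smooth compactness up to ambient dimension five, and this fails in dimensions six and seven.
\end{abstract}

\section{Introduction}

Let $N^{n+1}$ be a closed Riemannian manifold with $2\le n\le 6$. Sharp \cite{Sh} showed that a sequence of closed, connected, embedded minimal hypersurfaces with bounded volume and index at most $I$ subconverges to a smooth limit $M$. Two integers measure how far the convergence is from being smooth: the number $K$ of points where curvature concentrates, and the multiplicity $m$. His theorem gives $K\le I$, while $m$ is controlled only through the volume. We ask for the best bounds on both in terms of $I$.

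The work of Buzano--Sharp \cite{BS} and Chodosh--Ketover--Maximo \cite{CKM} describes the concentration by complete minimal hypersurfaces $\Sigma\subset\R^{n+1}$ of finite total curvature. For $n=2$, Ambrozio--Buzano--Carlotto--Sharp \cite[Section 2]{ABCS} bounded $m$ by the numbers of ends $b(\Sigma)$. With the index estimate of Chodosh--Maximo \cite{CM} this gives $m\le I+1$ for two-sided $M$. They also proved that index one surfaces of a given positive genus are smoothly compact in a three-sphere of positive scalar curvature. For index one spheres they were left with the alternative of a double sphere with one catenoidal neck \cite[Section 1]{ABCS}.

For $n\ge3$ the known estimates for the number of ends come from the harmonic one-forms of Ros \cite{Ros} and C.~Li \cite{Li}. Chodosh--Gianocca \cite{CG} proved that index one forces $b=2$, and that $b\le 3\ind(\Sigma)-1$ when $n=3$. J.~Li \cite{JL} then obtained $b\le\binom{n+1}{2}(\ind(\Sigma)-1)+2$ in general. These estimates also control the first Betti number, which we do not consider.

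Here we prove $b\le2\ind(\Sigma)$ in every dimension and deduce $m+K\le 2I+1$ for two-sided limits. When $n=2,3$ we go on to the optimal bounds $m\le I$ and $K\le I-1$. In particular the alternative in \cite{ABCS} never occurs. We also show that $K\le I$ cannot be improved when $n=5,6$.

There are two ideas. The first is to test the second variation on harmonic spinors with prescribed limits along the ends. Each end supplies as many parameters as a spinor has components, so the dimension cancels from the count. Asymptotically constant harmonic spinors are familiar from Witten \cite{Wi}, and summing the second variation over a basis is as in Micallef \cite{Mi} and Ros \cite{Ros}. Square integrable harmonic spinors on stable hypersurfaces were studied by Bei--Pipoli \cite{BP}. Our use of a dilation to gain a last unit of index is close to that in \cite{CG}.

The second idea is that necks pull the sheets together, so the ambient metric must push them apart. In low dimensions this forces the simultaneous translation of all the sheets to be unstable, and this instability is independent of those in the necks. It may be compared with the extra parameter in the catenoid estimate of Ketover--Marques--Neves \cite{KMN}, where the doubled surface is itself unstable.

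\section{Statement of results}

Throughout, $N$ carries a fixed smooth metric. The index is that of the second variation, which for a two-sided hypersurface with unit normal $\nu$ is
\[
Q(u,v)=\int\la\nabla u,\nabla v\ra-(|A|^2+Ric_N(\nu,\nu))uv,\qquad Q(u):=Q(u,u).
\]
We start from the following result.

\begin{theorem}[{\cite[Theorem 2.3 and Claims 5--6]{Sh}}]\label{sharp}
Let $2\le n\le6$ and let $M_k\subset N^{n+1}$ be closed, connected, embedded minimal hypersurfaces in a closed manifold, with $\mathcal H^n(M_k)\le\Lambda$ and $\ind(M_k)\le I$. A subsequence converges as varifolds to $mM$, where $m\in\mathbb N$ and $M$ is closed, connected, embedded and minimal with the same bounds. The convergence is smooth and graphical away from a set $\Y$ of $K\le I$ points, and $\Y=\emptyset$ if $m=1$. If $m\ge2$ and $M$ is two-sided, then $M$ carries a positive Jacobi field.
\end{theorem}

We pass to subsequences freely. In particular we arrange that $\sup|A_{M_k}|\to\infty$ in every neighbourhood of each point of $\Y$, and call these points \emph{concentration points}. If $M$ is two-sided and $\Y=\emptyset$, then $m=1$ because $M_k$ is connected.

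\begin{theorem}\label{main}
In the situation of Theorem \ref{sharp}, suppose that $\Y\ne\emptyset$.
\begin{enumerate}
\item If $M$ is two-sided then $m+K\le2I+1$. If $M$ is one-sided then $\lceil m/2\rceil+K\le 2I+1$.
\item If $M$ is two-sided and $n\in\{2,3\}$, then $m\le I$ and $K\le I-1$.
\item If $M$ is two-sided, $n=4$ and $m=2$, then $K\le I-1$.
\end{enumerate}
\end{theorem}

The next result, proved in the appendix, shows that part 2 is optimal for every $I$ and that part 3 does not extend to higher dimensions.

\begin{theorem}\label{examples}
Each of the following occurs in Theorem \ref{sharp} for some smooth metric on any given closed manifold $N^{n+1}$, with $M$ a two-sided sphere:
\begin{enumerate}
\item $K=I-1$ and $m=2$, for any $2\le n\le 6$ and $I\ge2$;
\item $m=I$, for any $2\le n\le 6$ and $I\ge2$;
\item $K=I$ and $m=2$, for $n\in\{5,6\}$ and any $I\ge1$.
\end{enumerate}
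\end{theorem}

We obtain a smooth compactness theorem with no assumption on the curvature.

\begin{cor}\label{one}
Let $2\le n\le4$ and let $N^{n+1}$ be closed and contain no closed embedded one-sided minimal hypersurface; for instance, let $N$ be simply connected. Then the closed, connected, embedded minimal hypersurfaces with volume at most $\Lambda$ and index at most one form a compact set under smooth, single-sheeted convergence. For $n=5,6$ this fails for some metric on $S^{n+1}$.
\end{cor}

\begin{proof}
If $I=1$ and $\Y\neq\emptyset$, part 1 of Theorem \ref{main} gives $m=2$. Parts 2 and 3 then give $K=0$, a contradiction. The last statement is part 3 of Theorem \ref{examples}.
\end{proof}

Part 1 of Theorem \ref{main} rests on a Euclidean estimate with no upper restriction on the dimension.

\begin{theorem}\label{ends}
Let $n\ge3$ and let $\Sigma^n\subset\R^{n+1}$ be a complete, connected, embedded, non-flat minimal hypersurface with $\int_\Sigma|A|^n<\infty$. Then its number of ends satisfies $b(\Sigma)\le2\ind(\Sigma)$.
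\end{theorem}

\begin{remark}
Equality holds for the catenoid. Together with Schoen's theorem on two ends \cite{Sch}, Theorem \ref{ends} recovers the classification of index one in \cite{CG}. We expect that $b(\Sigma)\le\ind(\Sigma)+1$, which would give $m\le I+1$ for two-sided limits when $4\le n\le6$, but we have not proved this. Nor do we decide whether $K=I$ can occur for a two-sided limit when $n=4$ and $m\ge3$.
\end{remark}

\section{Supporting results}

\subsection{Blow-ups}

A \emph{bubble} is a complete, connected, embedded, non-flat minimal hypersurface of $\R^{n+1}$ with finite total curvature. It is proper and two-sided, and outside a compact set it consists of finitely many graphs over one hyperplane. For $n\ge3$ each graph function is a constant plus $O(|x|^{2-n})$, with the corresponding bounds on derivatives (\cite{Sch}; see also \cite[Section 3]{CG}). For $n=2$, Chodosh--Maximo \cite{CM} give $3\ind(\Sigma)\ge4b(\Sigma)-5$. As $b\geq 2$, it follows that
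\begin{equation}\label{cm}
b(\Sigma)\le\ind(\Sigma)+1\le2\ind(\Sigma)\qquad(n=2).
\end{equation}

Let $M_k$ be as in Theorem \ref{sharp}. A \emph{blow-up} is a subsequential limit of $M_k$, rescaled by $r_k^{-1}\to\infty$ about points $p_k$. We use the standard local form of Theorem \ref{sharp} (see \cite{BS,CKM}, which rely on \cite{SS,FC,Ty}). It says that a blow-up is a finite disjoint union of bubbles of multiplicity one and hyperplanes of integer multiplicity. The convergence is smooth and graphical away from at most $I$ concentration points, all of which lie on the hyperplanes. By the curvature estimate of Schoen--Simon \cite{SS}, the sequence is eventually unstable in any ball about a concentration point.

The next two lemmas are essentially known: compare \cite{CKM,So} for the first, and \cite{BS} and \cite[Section 2]{ABCS} for the second. We prove them in the form we need.

\begin{lemma}\label{curv}
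There are sets $P_k\subset M_k$ of at most $I$ points such that $|A|\min\{1,\dist(\cdot,P_k)\}\le C$ on $M_k$.
\end{lemma}

\begin{proof}
Fix a small $r_0$, and let $\varrho(x)$ be the largest $r\le r_0$ such that $M_k$ is stable in $B_r(x)$. This function is continuous, and $|A|\le C/\varrho$ by \cite{SS}. Choose $p_j$ successively to minimise $\varrho$ on $\{x\in M_k:\dist(x,p_i)\ge3\varrho(x)\text{ for all }i<j\}$, for as long as this set contains a point with $\varrho<r_0$. The balls $B_{3\varrho(p_j)/2}(p_j)$ are disjoint and unstable, so at most $I$ points are chosen. At the end every $x$ has $\varrho(x)=r_0$ or $3\varrho(x)>\dist(x,P_k)$.
\end{proof}

\begin{lemma}\label{count}
Let $\ell=m$ if $M$ is two-sided and $\ell=\lceil m/2\rceil$ otherwise. There are bubbles $\Sigma_1,\dots,\Sigma_J$ with $J\ge K$, each a component of a blow-up, such that
\begin{equation}\label{conn}
\ell-1\le\sum_{j}(b(\Sigma_j)-1).
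\end{equation}
They are \emph{separated}: given compact subsets of the $\Sigma_j$, the corresponding regions of $M_k$ are eventually disjoint.
\end{lemma}

\begin{proof}
Let $y$ be a concentration point of $M_k$ or of a rescaled sequence, at which the limit has multiplicity $q$. For small $\delta$ and large $k$, the set $M_k\cap\de B_\delta(y)$ consists of $q$ spheres, and each component of $M_k\cap B_\delta(y)$ reaches the boundary. Write $q-\df(y)$ for the number of these components. It does not depend on small $\delta$, and we may assume that it does not depend on large $k$. Put
\[
i(y)=\lim_{\delta\to0}\limsup_{k\to\infty}\ind(M_k\cap B_\delta(y)).
\]
We show by induction on $q+i(y)$ that there is a non-empty separated family of bubbles shrinking to $y$ with $\sum(b-1)\ge\df(y)$.

Let $p_k\to y$ maximise $|A|$ near $y$. Put $r=\dist(\cdot,p_k)$ and $\Theta=r|A|+|\la\nu,\de_r\ra|$. The blow-up at scale $|A|(p_k)^{-1}$ is smooth and non-flat. Hence, for some $\eta\in(0,1)$, we have $\Theta>\eta$ at points where $r$ is comparable to that scale. Decrease $\delta$ so that $\Theta<\eta/2$ on the limit in $\bar B_\delta(y)\setminus\{y\}$, and let $r_k$ be the largest $r\le\delta$ at which $\Theta\ge\eta$ occurs on $M_k$. Then $r_k\to0$, and $r$ has no critical point on $M_k\cap\{r_k<r\le\delta\}$, so this region is a product.

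Let $\Gamma$ be the blow-up at $(p_k,r_k)$, with components $\Gamma_\alpha$ of multiplicity $q_\alpha$ and concentration points $y'$. Counting components on a large sphere gives $q=\sum q_\alpha b(\Gamma_\alpha)$. Inside that sphere and away from the $y'$ there are $\sum q_\alpha$ components, and filling in a ball about $y'$ lowers their number by at most $\df(y')$. Therefore
\[
\df(y)\le\sum_{\Gamma_\alpha\text{ non-flat}}(b(\Gamma_\alpha)-1)+\sum_{y'}\df(y').
\]
Always $i(y')\le i(y)$. If $\Gamma$ is not a single hyperplane, each $y'$ has multiplicity less than $q$. If it is a single hyperplane, then it contains the origin and $\Theta$ vanishes on it. There is then a concentration point on the unit sphere, and by the choice of $p_k$ the origin is another. Both carry instability, so $i(y')<i(y)$ for all $y'$.

In either case the inductive hypothesis applies to each $y'$. We take the resulting bubbles together with the non-flat $\Gamma_\alpha$. This family is separated. It is non-empty, since if there is no $y'$ then $\Gamma$ is non-flat, $r_k|A|(p_k)$ being bounded below.

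Finally, the sheets of $M_k$ away from $\Y$ are ordered, up to reversal if $M$ is one-sided, so they form at least $\ell$ components. As $M_k$ is connected, $\ell-1\le\sum_{y\in\Y}\df(y)$.
\end{proof}

\subsection{Harmonic spinors on a bubble}

Let $\Sigma$ be a bubble with $n\ge3$, whose ends are graphs over $e^\perp$, $|e|=1$. Let $\pi$ be the projection onto $e^\perp$, and put
\[
z=\la x,e\ra,\qquad c=\la\nu,e\ra,\qquad w=|\nabla z|=\sqrt{1-c^2},\qquad u_0=\la\pi x,\nu\ra .
\]
Then $w=O(|x|^{1-n})$ and $|A|=O(|x|^{-n})$. Call an end \emph{positive} if $c\to1$ along it, and choose $\nu$ so that the number $b_+$ of positive ends is at least $b(\Sigma)/2$.

Let $\B$ be the completion of $C_c^\infty(\Sigma)$ in the norm $\|\nabla u\|_{L^2}$. By Hardy's inequality and the decay of $A$, the map $u\mapsto|A|u$ is compact from $\B$ to $L^2$. Thus $Q$ is continuous on $\B$ and has index $\ind(\Sigma)$ there. We have $u_0\in\B$.

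The set $\{c=-1\}$ lies in the critical set of the non-constant harmonic function $z$, which is an analytic set of codimension at least two. It therefore has zero capacity and connected complement.

At a point with $c>-1$, take an orthonormal tangent frame with $\nabla z=w\tau_1$, and write $\de_i$ for the derivative along $\tau_i$. Let $\hat\tau_i$ be the reflection of $\tau_i$ in $(\nu+e)^\perp$. This is an orthonormal basis of $e^\perp$, with
\[
\pi\tau_1=c\hat\tau_1,\qquad\pi\nu=-w\hat\tau_1,\qquad\hat\tau_i=\tau_i\quad(i\ge2).
\]
For a matrix $X$ put $\sigma(X)=(\tr X)^2-\tr(X^2)=\sum_{i\ne j}(X_{ii}X_{jj}-X_{ij}X_{ji})$. For $Y\in C_c^\infty(\Sigma,\R^{n+1})$ the second variation formula \cite[Section 9]{Si} reads
\begin{equation}\label{sv}
Q(\la Y,\nu\ra)=\int|\la dY,\nu\ra|^2+\sigma\big(\la\de_iY,\tau_j\ra\big).
\end{equation}

\begin{lemma}\label{real}
For $Y\in C_c^\infty(\Sigma,e^\perp)$ put $\hat Y_{ij}=\la\de_iY,\hat\tau_j\ra$. Then
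\begin{align}
Q(\la Y,\nu\ra)&=\int|\la dY,\nu\ra|^2+(1+c)\,\sigma(\hat Y),\label{r1}\\
Q(u_0,\la Y,\nu\ra)&=\int w^2\big((1+c)\hat Y_{11}-\tr\hat Y\big),\label{r2}\\
Q(u_0)&=-\int \big(w^4+(n-2)w^2\big).\label{r3}
\end{align}
\end{lemma}

\begin{proof}
The pull-back of the volume form of $e^\perp$ by $\pi x+tY$ has density $\det(\diag(c,1,\dots,1)+t\hat Y)$. By Stokes' theorem its $t$-derivatives integrate to zero. In its second derivative, the minor $\hat Y_{ii}\hat Y_{jj}-\hat Y_{ij}\hat Y_{ji}$ has coefficient $1$ if $1\in\{i,j\}$ and $c$ otherwise. In \eqref{sv} the coefficients are $c$ and $1$ respectively. Adding gives \eqref{r1}. Adding the two first variations in the same way gives $\int(1+c)\tr\hat Y=0$.

Now polarise \eqref{r1}, taking the second field equal to $\pi x$ near the support of $Y$. Its matrix is $\diag(c,1,\dots,1)$, so the integrand is
\[
cw^2\hat Y_{11}+(1+c)\big((n-2+c)\tr\hat Y+(1-c)\hat Y_{11}\big).
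\]
Subtracting $(n-1)(1+c)\tr\hat Y$ gives \eqref{r2}. Finally let $Y$ in \eqref{r2} be $\pi x$, cut off between radii $R$ and $2R$. Since $\hat Y$ stays bounded and $w\in L^2$, letting $R\to\infty$ gives \eqref{r3}.
\end{proof}

Fix a real Clifford module $S$ for $\R^{n+1}$, of dimension $s$. Thus $S$ is a Euclidean space on which vectors act skew-symmetrically, with $vv'+v'v=-2\la v,v'\ra$. For $\xi:\Sigma\to S$ put
\[
D\xi=\sum_i\tau_i\de_i\xi .
\]
This operator is elliptic, and formally self-adjoint since $\Sigma$ is minimal. We extend $Q$ to $S$-valued functions by summing over components. The index of a quadratic form on $V\otimes S$ is then $s$ times its index on $V$.

On $\{c>-1\}$ define
\[
\chi=(\nu+e)^{-1}\xi,\qquad T_i=(1+c)\de_i\chi,\qquad\hat D\chi=\sum_i\hat\tau_i\de_i\chi,\qquad\Phi\xi=(\pi\nu)\chi .
\]
We have $(\nu-e)(\nu+e)=-2e(\pi\nu)$ and $\tau_i(\nu+e)=-(\nu+e)\hat\tau_i$, and minimality gives $\sum\tau_i\de_i\nu=0$. Since $|\nu+e|^2=2(1+c)$, it follows that
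\begin{equation}\label{alg}
\Phi\xi=\tfrac12e(\nu-e)\xi,\qquad D\xi=-(\nu+e)\hat D\chi,\qquad|T|\le|d\xi|+|A||\xi|.
\end{equation}

Choose cut-off functions $\zeta_i$ with disjoint supports, where $\zeta_i$ is supported far out on the $i$-th end and equals one near infinity there. Let $\B_{\rm all}$ be the sum of $\B$ and the span of all the $\zeta_i$, and define $\B_+$ likewise using only the positive ends. By \eqref{alg}, $\Phi$ maps $\B_+\otimes S$ continuously into $\B\otimes S$.

\begin{lemma}\label{spin}
For $\xi\in\B_{\rm all}\otimes S$,
\begin{equation}\label{s1}
Q(\nu\xi)=\int2|D\xi|^2-|d\xi|^2 .
\end{equation}
For $\xi\in\B_+\otimes S$ and constant $\psi\in S$,
\begin{equation}\label{s2}
Q(\Phi\xi)=\int|D\xi|^2-|T|^2,\qquad Q(u_0\psi,\Phi\xi)=\int w^2\la\psi,\hat\tau_1T_1-\hat D\chi\ra .
\end{equation}
\end{lemma}

\begin{proof}
First let $\xi$ be smooth with compact support in $\{c>-1\}$. For an orthonormal basis $\psi_a$ of $S$, define $Y_a$ by $\la Y_a,v\ra=\la v\xi,\psi_a\ra$. The Clifford relations give
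\[
\sum_a\sigma\big(\la\de_iY_a,\tau_j\ra\big)=|D\xi|^2-\sum_{i,j}\la\tau_j\de_i\xi,\tau_i\de_j\xi\ra=2|D\xi|^2-2|d\xi|^2 .
\]
So summing \eqref{sv} over $a$ proves \eqref{s1}.

Next define $Y_a$ by $\la Y_a,v\ra=\la(\pi v)\chi,\psi_a\ra$. The same computation in \eqref{r1} gives the integrand
\[
w^2|d\chi|^2+2(1+c)\big(|\hat D\chi|^2-|d\chi|^2\big)=|D\xi|^2-|T|^2,
\]
and \eqref{r2} gives the second formula in \eqref{s2}.

All the terms are continuous in $\xi$, by \eqref{alg} and $w^2|\hat D\chi|\le w|D\xi|$. As $\{c=-1\}$ has zero capacity, the identities hold on $\B\otimes S$. By locality and density, the polarised quadratic identities hold as soon as one argument lies in $\B\otimes S$.

It remains to check a complement of $\B\otimes S$. Each component $u$ of $\nu$ is a Jacobi field with $|\nabla u|=O(|x|^{-n})$, so $Q(\zeta_iu)=\int u^2|\nabla\zeta_i|^2$. Hence for $\xi=\zeta_i\psi'$, with $\psi'$ a unit constant, both sides of \eqref{s1} equal $\int|\nabla\zeta_i|^2$. On a positive end take instead $\chi=\zeta_i\psi'$. Both sides of the first formula in \eqref{s2} then equal $\int w^2|\nabla\zeta_i|^2$. The second formula follows by cutting $\chi$ off at a large radius, since $w\in L^2$.
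\end{proof}

\begin{lemma}\label{exist}
The kernel of $D$ has dimension at least $b(\Sigma)s$ on $\B_{\rm all}\otimes S$, and at least $b_+s$ on $\B_+\otimes S$.
\end{lemma}

\begin{proof}
By \eqref{s1}, $\|d\xi\|^2_{L^2}\le2\|D\xi\|_{L^2}^2+\||A|\xi\|_{L^2}^2$. The last term is compact, so $D:\B\otimes S\to L^2$ has closed range and finite-dimensional kernel. An $L^2$ spinor orthogonal to the range solves $D\xi=0$. Applying the estimate to its cut-offs shows that it lies in $\B\otimes S$. Thus $D$ is Fredholm with non-negative Fredholm index. Each end added to the domain raises this by $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
Let $\xi\in\B_+\otimes S$ solve $D\xi=0$, and let $\psi\in S$. By \eqref{s2} and \eqref{r3},
\[
Q(\Phi\xi+u_0\psi)=-\int\Big(|\hat\tau_1T_1-w^2\psi|^2+\sum_{i\ge2}|T_i|^2+(n-2)w^2|\psi|^2\Big).
\]
This is negative unless $\psi=0$ and $\chi$ is constant, which excludes a space of dimension at most $s$. The pairs $(\xi,\psi)$ form a space of dimension at least $b_+s+s$, so $Q$ has index at least $b_+s$ on $\B\otimes S$. Hence $\ind(\Sigma)\ge b_+\ge b(\Sigma)/2$.
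\end{proof}

If the ends are allowed to move, the factor two disappears.

\begin{lemma}\label{free}
For every $\delta>0$ there is a $b(\Sigma)$-dimensional space of smooth functions $v$ on $\Sigma$ with the following properties. Each $v$ equals $a_ic$ near infinity on the $i$-th end, for constants $a_i=a_i(v)$, and $Q(v)<\delta\sum a_i^2$ whenever $v\ne0$.
\end{lemma}

\begin{proof}
Let $\xi\in\B_{\rm all}\otimes S$ be a non-zero solution of $D\xi=0$, with $\xi-\sum\zeta_i\psi_i\in\B\otimes S$. Then $\nu\xi-\sum\zeta_ic\,e\psi_i\in\B\otimes S$, and \eqref{s1} gives $Q(\nu\xi)-\delta\sum|\psi_i|^2<0$. By Lemma \ref{exist}, the form $Q(v)-\delta\sum a_i^2$ has index at least $b(\Sigma)$ on $\B_{\rm all}$. Functions of the stated kind are dense in that space.
\end{proof}

\section{Proof of Theorem \ref{main}}

Below, $C$ and $c_0$ denote positive constants independent of $k$, which may change from line to line.

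Take the bubbles of Lemma \ref{count}. On each, choose a negative subspace of $C_c^\infty$ of maximal dimension and transplant it to $M_k$. The supports are disjoint and the scales tend to zero. We therefore obtain spaces $V_k$ with
\begin{equation}\label{Vk}
\dim V_k=\sum_j\ind(\Sigma_j)\ge J\ge K,\qquad Q(\psi)\le-c_0\|\psi\|_{W^{1,2}}^2\quad\text{on }V_k .
\end{equation}
In particular $\dim V_k\le I$. By \eqref{conn}, \eqref{cm} and Theorem \ref{ends},
\[
\ell-1\le\sum_j(2\ind(\Sigma_j)-1)\le2I-K,
\]
which is part 1.

From now on $M$ is two-sided and $n\le4$. Let $\varphi$ be a positive Jacobi field on $M$. The implicit function theorem foliates a neighbourhood of $M$ by hypersurfaces of constant mean curvature, as in \cite{BBN}. Following the orthogonal trajectories gives coordinates $(x,t)\in M\times(-t_0,t_0)$ in which the metric is $g_t+\rho^2dt^2$, with $\rho(\cdot,0)=\varphi$. The mean curvature $\mu(t)=\dv(\rho^{-1}\de_t)$ of the slices satisfies $\mu(0)=\mu'(0)=0$.

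Eventually $M_k$ lies in this neighbourhood. It is then two-sided, because any loop can be pushed off it vertically. On $M_k$ put
\[
f=\la\de_t,\nu\ra=\rho c,\qquad w=\sqrt{1-c^2}=\rho|\nabla t|,\qquad E=\int_{M_k}w^2 .
\]
Let $t(M_k)=[t_-,t_-+d]$, and let $\lambda$ be the maximum of $|\mu'|$ on this interval. Then $d>0$, and $E,d,\lambda\to0$.

The Lie derivative of the metric along $\de_t$ has no mixed terms. So along any hypersurface the tangential divergence of $\de_t$ is $\rho\mu(t)+B(\nu',\nu')$, where $B$ is a fixed smooth tensor and $\nu'$ is the part of $\nu$ tangent to the slices. Note that $|\nu'|=w$. On $M_k$ this gives
\begin{equation}\label{eq}
\dv(\rho^2\nabla t)=\rho\mu(t)+O(w^2).
\end{equation}
Differentiating the first variation formula for $\de_t$ along a normal variation $\psi\nu$ gives
\begin{equation}\label{Qf}
Q(f,\psi)=\int\psi\big(c\mu'(t)+\mu(t)\de_\nu\rho\big)+O\Big(\int w(|\psi|+|\nabla\psi|)\Big).
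\end{equation}

\paragraph{Claim 1: $M_k$ is graphical outside balls of radius comparable to $d$, and $E\ge c_0d^{\max\{n,3\}}$.}
Project the points of Lemma \ref{curv} to $M$. Select \emph{centres} among them whose mutual distances are $\gg d$, so that every projected point is within $O(d)$ of a centre. Let $r$ be the distance in $M$ to the set of centres.

If $R_0$ is large, then $|\nabla^2t|\le C/r$ on $M_k\cap\{r\ge R_0d/2\}$. Since $t$ oscillates by $d$, interpolation along geodesics gives $|\nabla t|\le C\sqrt{d/r}$ for $r\ge R_0d$. Thus over $\Omega_k=\{r\ge R_0d\}$ the hypersurface $M_k$ consists of $m$ graphs $t=u_1<\dots<u_m$ with small gradient.

The holes of $\Omega_k$ are small compared with their mutual distances, so functions extend across them with a uniform bound on the Dirichlet energy. Let $t_i$ be the mean of $u_i$. The Sobolev--Poincar\'e inequality on $M$ gives
\begin{equation}\label{sob}
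\|u_i-t_i\|^2_{L^p(\Omega_k)}\le CE,\qquad p=\tfrac{2n}{n-2}\ \text{ if }n\ge3,\qquad p=4\ \text{ if }n=2 .
\end{equation}

Suppose that $E=o(d^{\max\{n,3\}})$. As $M_k$ is connected, there is $p_k\in M_k$ with $|t(p_k)-t_i|\ge d/(4m)$ for all $i$. On the blow-up at $(p_k,d)$ we have $w=0$, so it contains the horizontal hyperplane through the origin. Hence some $u_i$ equals $t(p_k)+o(d)$ on a ball of radius $d$ in $\Omega_k$. Now \eqref{sob} gives $d^{2+2n/p}\le CE$, a contradiction.

\paragraph{Claim 2: $\mu''(0)=0$, and if $n\le 3$ then $\mu'=-\lambda(1+o(1))$ on $t(M_k)$.}
If $\mu''(0)\neq0$, then $\mu$ has one sign near zero. The strong maximum principle in \eqref{eq} then makes $t$ constant on $M_k$, which is false.

Evaluating \eqref{eq} at the extrema of $t$ gives
\begin{equation}\label{signs}
\mu(t_-)\ge0\ge\mu(t_-+d).
\end{equation}
So $\mu$ vanishes at some $t_*\in t(M_k)$, and $|\mu|\le\lambda d$ on that interval. Testing \eqref{eq} with $t-t_*$ gives
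\begin{equation}\label{energy}
(1+O(d))E=-\int\rho\,\mu(t)(t-t_*)\le C\lambda d^2 .
\end{equation}
In particular $\mu'$ is negative somewhere on $t(M_k)$. By Claim 1,
\begin{equation}\label{lam}
\lambda\ge c_0d,\ \ \sqrt E=o(\lambda)\quad(n\le3);\qquad\lambda\ge c_0d^2,\ \ \sqrt E\le C\lambda\quad(n=4).
\end{equation}
Since $\mu''(0)=0$, the oscillation of $\mu'$ on $t(M_k)$ is $o(d)$. For $n\le3$ this is $o(\lambda)$, which proves the claim.

\paragraph{Claim 3: $\int(w+w^2|A|)=o(\lambda)$, and $E\le Cd^4$ if $n=4$.}
Split $M_k$ at distance $\varrho=E^{1/n}$ from $P_k$. Lemma \ref{curv} and the monotonicity formula give
\[
\int w^2|A|\le C(\varrho^{n-1}+E/\varrho)\le CE^{(n-1)/n}.
\]
Also $\int w\le C\sqrt E$. By \eqref{lam} this settles $n\le3$, and for $n=4$ it settles the term $w^2|A|$.

Let $n=4$. Let $\zeta$ be the logarithmic cut-off in $r$ which vanishes for $r\le R_0d$ and equals one for $r\ge Rd$. Then $\|\nabla\zeta\|_{L^4}\le\eta(R)$ for large $k$, where $\eta(R)\to0$ as $R\to\infty$. On the $i$-th sheet let $t_i'$ be the mean of $t$ with weight $\rho\zeta^2$; inequality \eqref{sob} also holds with $t_i'$. Test \eqref{eq} on this sheet with $\zeta^2(t-t_i')$. The choice of $t_i'$ allows us to replace $\mu(t)$ by $\mu(t)-\mu(t_i')$. Summing over the sheets,
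\[
\int\zeta^2w^2\le C\sum_i\int_{\Omega_k}(|\nabla\zeta|^2+\lambda)(u_i-t_i')^2\le C(\eta^2+\lambda)E .
\]
The rest of $M_k$, where $r\le Rd$, has volume at most $C(Rd)^4$. Fixing $R$ large gives $E\le Cd^4$. Moreover
\[
\int w\le C\big(\eta+\sqrt\lambda+(Rd)^2\big)\sqrt E .
\]
Letting $k\to\infty$ and then $R\to\infty$ gives $\int w=o(\sqrt E)=o(\lambda)$, and the claim is proved.

\medskip
Fix a smooth $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. For a fixed $R\ge R_0$ and $a\in\R^m$, let $\zeta_a$ equal $a_i\theta(r/(Rd))$ on the $i$-th sheet and zero elsewhere. Then $\int|\nabla\zeta_a|^2\le C|a|^2d^{n-2}$.

For any $\zeta$ we have $Q(f\zeta)=Q(f,f\zeta^2)+\int f^2|\nabla\zeta|^2$, and $|\nabla f|\le C(1+w|A|)$. So \eqref{Qf}, \eqref{lam} and Claim 3 give
\begin{align}
Q(f)&=\int\rho\mu'(t)+o(\lambda),\label{Q1}\\
Q(f\zeta_a)&=\int f^2|\nabla\zeta_a|^2+\int\rho\mu'(t)\zeta_a^2+o(\lambda)|a|^2 .\label{Q2}
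\end{align}

\paragraph{Claim 4: If $Q(f)\le-c_0\lambda$, then $\dim V_k\le I-1$.}
By \eqref{Qf} and \eqref{lam}, $|Q(f,\psi)|\le C\lambda\|\psi\|_{W^{1,2}}$. Since $\lambda^2=o(\lambda)$, it follows from \eqref{Vk} that $Q$ is eventually negative definite on $V_k\oplus\R f$, and that this sum is direct. This proves the claim.

\medskip
For $n\le3$ the hypothesis of Claim 4 holds by Claim 2 and \eqref{Q1}, so $K\le I-1$. For $n=2$, \eqref{conn} and \eqref{cm} also give $m-1\le\dim V_k\le I-1$. The next claim completes part 2.

\paragraph{Claim 5: If $n=3$ then $m\le I$.}
Blow up at scale $d$ over each centre, at height $t_-$. The limits lie in horizontal slabs, so their components $\Gamma$ are horizontal hyperplanes and bubbles with horizontal ends. Count a hyperplane of multiplicity $q$ as $q$ components. At each centre the ends then correspond bijectively to the $m$ sheets. On $\Gamma$ the function $f$ converges to $f_\Gamma$, a positive constant multiple of $c$.

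By \eqref{lam} we can fix $\delta>0$ with $\lambda\int_M\varphi\ge2(I+1)\delta d$. On each $\Gamma$ there is a $b(\Gamma)$-dimensional space $W_\Gamma$ of functions $v$ which vanish near the concentration points, equal $a_if_\Gamma$ near infinity on the end belonging to the $i$-th sheet, and satisfy
\[
Q(v)<\delta\sum_{\text{ends of }\Gamma}a_i^2\qquad(v\ne0).
\]
For a bubble this is Lemma \ref{free}. For a hyperplane take a constant, cut off near the concentration points.

Let $W$ consist of those $(a,(v_\Gamma))\in\R^m\oplus\bigoplus W_\Gamma$ for which the constants of each $v_\Gamma$ are the corresponding entries of $a$. These are $\sum b(\Gamma)$ linear conditions, so $\dim W\ge m$.

Take $R$ so large that all concentration points of the blow-ups lie well inside $\{r<Rd\}$, and write $\zeta_a$ also for its limit on $\Gamma$. For an element of $W$, the functions $v_\Gamma-f_\Gamma\zeta_a$ have compact support away from the concentration points. Transplant them to $M_k$, and let $\psi$ be their sum. Since $Q(f_\Gamma\zeta_a)=\int_\Gamma f_\Gamma^2|\nabla\zeta_a|^2$, smooth convergence gives
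\[
d^{-1}\Big(\int f^2|\nabla\zeta_a|^2+2Q(f\zeta_a,\psi)+Q(\psi)\Big)\longrightarrow\sum_\Gamma Q(v_\Gamma).
\]
By \eqref{Q2} and Claim 2, uniformly on the unit sphere of $W$,
\[
d^{-1}Q(f\zeta_a+\psi)\le\sum_\Gamma Q(v_\Gamma)-(I+1)\delta|a|^2+o(1).
\]
There are at most $I$ centres, so the quadratic form on the right is negative definite on $W$. Hence $m\le\ind(M_k)\le I$.

\paragraph{Claim 6: If $n=4$ and $m=2$ then $\dim V_k\le I-1$.}
We first locate the sheets. Blow up at scale $d$ about a maximum point of $t$. By the maximum principle the limit contains the horizontal hyperplane through the origin. So for any $L$, some $u_i$ equals $t_-+d+o(d)$ on a ball of radius $Ld$ in $\Omega_k$. By \eqref{sob} and $E\le Cd^4$, the mean $t_i$ is within $Cd/L+o(d)$ of $t_-+d$. The same argument applies at a minimum point. Thus $(t-t_-)/d$ tends in $L^2$ to $0$ on the lower sheet and to $1$ on the upper sheet.

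Put $p_k(\tau)=\mu(t_-+\tau d)/(\lambda d)$. On $[0,1]$ we have $|p_k|\le1$ and $\max|p_k'|=1$. As $\lambda\ge c_0d^2$, the fourth derivative of $p_k$ tends to zero locally uniformly. So $p_k$ converges in $C^3_{\rm loc}(\R)$ to a polynomial $p$ of degree at most three, with $\max_{[0,1]}|p'|=1$. By \eqref{signs}, $p(0)\ge0\ge p(1)$. By \eqref{Q1},
\[
Q(f)=\lambda\Big((p'(0)+p'(1))\int_M\varphi+o(1)\Big).
\]

Suppose that $\mu'''(0)\ne0$. Then $\mu'$ has one sign near zero, and $\mu'\le0$ by \eqref{energy}. So $p'$ is a non-zero polynomial of degree at most two with $p'\le0$ on $\R$. It has at most one zero, and Claim 4 applies.

Suppose that $\mu'''(0)=0$. Then $p$ has degree at most two, so $p'(0)+p'(1)=2(p(1)-p(0))\le0$. Claim 4 applies unless $p(0)=p(1)=0$.

In this last case \eqref{energy} gives $E=o(\lambda d^2)$, so $d^2=o(\lambda)$ by Claim 1. Also $p'=-1$ at one endpoint of $[0,1]$. Let $a$ be one on the corresponding sheet and zero on the other. Then \eqref{Q2} gives
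\[
Q(f\zeta_a)=-\lambda\Big(\int_M\varphi+o(1)\Big)<0 .
\]
Each $\Sigma_j$ has scale $O(d)$, since otherwise it would lie in a hyperplane. By Lemma \ref{curv} the functions in $V_k$ are therefore supported in $\{r<Rd\}$ for a fixed large $R$. With this $R$ they have support disjoint from $f\zeta_a$, and the claim follows. This proves part 3. \qed

\appendix
\section{Proof of Theorem \ref{examples}}

Give $M=S^n$ a metric $h$ containing $K$ disjoint flat balls of radius two. Let $B_j$ be the concentric unit balls and $X=M\setminus\bigcup B_j$. On $M\times\R$ take $g_0=h+\varphi^2dt^2$, where $\varphi\ge1$ and $\varphi=1$ near $\bigcup\bar B_j$. For $v$ on $X$, let $\bar v_j$ be its mean on $\de B_j$, and put
\[
\cD(v)=\int_X\varphi^2|\nabla v|^2,\qquad\var(v)=\sum_j\int_{\de B_j}(v-\bar v_j)^2 .
\]
If $\varphi=L$ on $X$ outside a collar of width $\delta$, then integration across the collar and the trace inequality give $\var(v)\le C(\delta+L^{-2})\cD(v)$. We fix $\varphi$ so that
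\begin{equation}\label{stek}
n\var(v)\le\tfrac14\cD(v).
\end{equation}
Fix also a smooth $W\ge0$, supported in the interior of $X$, with $\int_XW=1$.

We shall construct hypersurfaces $M_\eps\to m(M\times\{0\})$ which are minimal for metrics $e^{2\phi/n}g_0$, where $\phi=\phi_\eps\to0$ smoothly on $M\times[-1,1]$. This suffices. Translate $M_{\eps_k}$ and $\phi_{\eps_k}$ to height $2^{-k}$, and cut $\phi_{\eps_k}$ off inside the slab $|t-2^{-k}|<2^{-k-2}$. These slabs are disjoint. If $\eps_k\to0$ fast enough, we obtain one smooth metric on $S^n\times(-1,1)$, and this can be implanted in any $N$.

A graph $t=u$ over $X$ has area $\int e^{\phi(x,u)}\sqrt{1+\varphi^2|\nabla u|^2}$. On graphical parts we write normal variations as $v\la\de_t,\nu\ra$.

\paragraph{The necks.}
Over $B_j$ we use vertical translates of the catenoid $t=\pm U(r)$, $\eps\le r\le1$, where
\[
U(r)=\eps\int_1^{r/\eps}(\tau^{2n-2}-1)^{-1/2}\,d\tau .
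\]
Its flux is $F=\omega\eps^{n-1}$, with $\omega=|S^{n-1}|$, and its height is $H(F)=2U(1)$. The height is asymptotic to a multiple of $\eps$ if $n\ge3$, and to $2\eps|\log\eps|$ if $n=2$. Put $\beta^0=F/H$ and $\beta=1/H'(F)$. From $\eps\de_\eps U=U-rU'$ we get $\beta=(n-1)F/(H-2U'(1))$. Hence
\begin{equation}\label{beta}
\beta^0\to0,\qquad\beta-\beta^0\ge c_0\beta^0/|\log\eps|,\qquad F^2=o(\beta^0/|\log\eps|).
\end{equation}

Let $Q_C$ be the second variation of the neck when its two boundary spheres move vertically with speeds $v^\pm$. We claim that, under one linear condition on the radial part of the variation,
\begin{equation}\label{neck}
Q_C\ge\beta(\bar v_j^+-\bar v_j^-)^2-n\sum_\pm\int_{\de B_j}(v^\pm-\bar v_j^\pm)^2 .
\end{equation}
Indeed, a radial variation is the $Q_C$-orthogonal sum of a Jacobi field and a function vanishing on the boundary. The Jacobi field contributes $\beta(\bar v_j^+-\bar v_j^-)^2$, because the derivative of the area with respect to $H$ is $F$. The other term is non-negative under one linear condition, because the catenoid has index one \cite{TZ}.

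For the non-radial modes, horizontal translations show that $r^{1-n}$ is a positive solution of the Jacobi equation in the first spherical mode. Factoring it out bounds $Q_C$ below by the boundary term $-(n-1+o(1))\sum_\pm\int(v^\pm)^2$. This proves \eqref{neck}.

\paragraph{Parts 1 and 3.}
Using a fixed cut-off, choose $u$ on $X$ with $u=U(r)$ near $\de X$ and $u=H/2+O(F)$ in every $C^l$ norm. Let $M_\eps$ consist of the graphs of $\pm u$ and the $K$ necks. Put
\[
\phi=\alpha(x)(t^2-u^2)+\gamma W(x)(t^2-u^2)^2,\qquad 2\alpha uG=\dv(G^{-1}\varphi^2\nabla u),
\]
where $G=\sqrt{1+\varphi^2|\nabla u|^2}$ and $\gamma=\gamma_\eps\to0$ is a constant. The equation defining $\alpha$ says that $M_\eps$ is minimal. The function $\alpha$ vanishes near $\de X$ and is $O(\beta^0)$ in every $C^l$, so $\phi\to0$ smoothly.

Differentiate the area of the graphs twice and use \eqref{neck}. Under $K$ linear conditions we obtain
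\begin{multline}\label{two}
Q\ge\sum_\pm\Big(\cD(v^\pm)-n\var(v^\pm)+\int_X(2\alpha+8\gamma Wu^2)(v^\pm)^2-CF^2\|v^\pm\|^2_{W^{1,2}}\Big)\\
+\beta\sum_j(\bar v_j^+-\bar v_j^-)^2 .
\end{multline}

If $n\ge5$, take $\gamma=\sqrt\eps$. Then $\gamma u^2$ is of order $\eps^{5/2}$, while $\alpha=O(\eps^{3})$. By \eqref{stek} and the inequality $\|v\|^2_{W^{1,2}}\le C(\cD(v)+\int Wv^2)$, the right side of \eqref{two} is non-negative. So $\ind(M_\eps)\le K$, which gives part 3.

For general $n$, take $\gamma=0$. The right side of \eqref{two} splits into the cases $v^+=v^-$ and $v^+=-v^-$. In the first it is non-negative under the further condition $\int_Xv^+=0$.

In the second, write $v=v^+=(2u/H)\zeta$, so that $\zeta=v$ on $\de X$. The equation for $\alpha$ and an integration by parts give
\[
\cD(v)+\int_X2\alpha v^2=(1+o(1))\cD(\zeta)-\frac{2\beta^0}{\omega}\int_{\de X}v^2+O(F^2)\|v\|^2_{W^{1,2}} .
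\]
By \eqref{stek}, the right side of \eqref{two} is then at least
\[
\cD(\zeta)+4(\beta-\beta^0)\sum_j\bar v_j^2-CF^2\|v\|^2_{W^{1,2}} .
\]
This is non-negative by \eqref{beta} and the Poincar\'e inequality. So $\ind(M_\eps)\le K+1$, which gives part 1.

\paragraph{Part 2.}
These examples resemble the spheres of Bettiol--Piccione \cite{BePi} in long ellipsoids. Fix $m\ge2$. Take two balls, centred at the poles, and let $h,\varphi,W$ be rotationally symmetric. Put $\phi=-\lambda Wt^2/2$ with $\lambda=\kappa F/H$, where $\kappa$ ranges over a compact subset of $(0,\infty)$. A graph is minimal when
\[
\dv(a\varphi^2\nabla u)+\lambda Wbu=0,\qquad a=e^\phi/G,\quad b=e^\phi G .
\]

Start with the disc $B_1\times\{-H\}$ and continue it as a rotationally symmetric minimal hypersurface. It crosses $X$ as a graph $u_1$ and arrives with upward flux $F_1>0$. It then forms a neck of height $H(F_1)$, returns across $X$ as a graph $u_2$, and so on while the fluxes $F_i$ stay positive. As $\eps\to0$ we have $u_i/H\to t_i$ and $F_i/F\to f_i$, locally uniformly on the set of $\kappa$ where the preceding $f_j$ are positive. The limits satisfy
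\[
t_1=-1,\qquad f_0=0,\qquad f_i=f_{i-1}-\kappa t_i,\qquad t_{i+1}=t_i+f_i^{1/(n-1)} .
\]

For small $\kappa$ all of $f_1,\dots,f_m$ are positive, while $f_2<0$ for large $\kappa$. Suppose that $\kappa_j$ is the first positive zero of $f_j$, and that $f_1,\dots,f_{j-1}>0$ on $(0,\kappa_j]$. At $\kappa_j$ we have $t_{j+1}=t_j>0$, so $f_{j+1}<0$. Thus $f_{j+1}$ changes sign in $(0,\kappa_j)$. By induction there is a compact interval on which $f_1,\dots,f_{m-1}>0$ and $f_m$ changes sign.

For small $\eps$ we can therefore choose $\kappa$ with $F_m=0$, and we may assume that these $\kappa$ converge. The hypersurface then closes up with a horizontal disc. On a sheet with $t_i\ne0$ the flux is monotone, and on a sheet with $t_i=0$ it is $F(f_i+o(1))>0$. So the height is non-decreasing along the profile curve. We obtain an embedded minimal sphere $M_\eps$ with $m$ sheets and $m-1$ necks.

It remains to show that $\ind(M_\eps)\le m$. The two discs contribute non-negatively to $Q$. Since $\lambda H=O(F)$, the $i$-th graph contributes
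\[
\int_X\big(a_i\varphi^2|\nabla v_i|^2-\lambda Wb_iv_i^2\big)+O(F^2)\|v_i\|^2_{W^{1,2}} .
\]
By \eqref{neck} and \eqref{stek}, $Q\ge0$ on the non-radial modes.

On radial variations, impose the $m-1$ conditions from \eqref{neck} and the condition $\sum\int Wb_iv_i=0$. Let $[v]_i$ be the jump across the $i$-th neck, whose constants are $\beta_i^0$ and $\beta_i$. Put
\begin{gather*}
\cN=\sum\int a_i\varphi^2|\nabla v_i|^2+\sum\beta_i^0[v]_i^2,\qquad\cN_1=\sum\cD(v_i)+\sum[v]_i^2,\\
\mathcal W=\lambda\sum\int Wb_iv_i^2 .
\end{gather*}
Regard each neck as an interval of conductance $\beta_i^0$ and zero mass. Then $\cN/\mathcal W$ is the Rayleigh quotient of a one-dimensional Neumann problem. The heights $(u_i)$ form a monotone, non-constant eigenfunction with eigenvalue one. By Sturm's oscillation theorem this is the first positive eigenvalue, so $\mathcal W\le\cN$.

The Poincar\'e inequality also gives $\sum\|v_i\|^2_{W^{1,2}}\le C\cN_1$. Hence $\mathcal W\le(1-\eps)\cN+C\eps\lambda\cN_1$, and
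\[
Q\ge\eps\cN+\sum(\beta_i-\beta_i^0)[v]_i^2-C(\eps\lambda+F^2)\cN_1 .
\]
By \eqref{beta}, $\beta_i-\beta_i^0\ge c_0\lambda/|\log\eps|$, while $\eps\lambda+F^2$ is both $o(\eps)$ and $o(\lambda/|\log\eps|)$. So $Q\ge0$ under $m$ linear conditions, and part 2 follows with $I=m$. \qed

\end{document}
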